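\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,esint,amsmath,mathrsfs,amsthm,enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\sP}{\mathscr{P}}
\newcommand{\sW}{\mathscr{W}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\veps}{\varepsilon}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\esssup}{ess\,sup}
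\DeclareMathOperator*{\essinf}{ess\,inf}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title[Very weak solutions of anisotropic diffusion equations]{Optimal uniqueness and nonuniqueness results for very weak solutions of anisotropic degenerate parabolic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Brezis--Crandall uniqueness theorem fails for anisotropic diffusions, and we find how many singular values of the diffusion matrix it can tolerate. The equation is
\[
\partial_t u+\diver F(u)=\textstyle\sum_{i,j}\partial^2_{x_ix_j}\cA_{ij}(u),\qquad A=\cA'\geq0,
\]
in the sense of distributions and without entropy conditions. A value of $u$ is singular unless $A$ is continuous and positive definite near it. With at most one singular value, every bounded solution is the entropy solution. With two, uniqueness can fail in $L^\infty\cap C_tL^1_x$ in every dimension $d\geq2$, for $F=0$ and a diagonal $A$ which is either $C^\infty$ or uniformly elliptic. This gives a negative answer to a question of Barbu and R\"ockner on nonlinear Fokker--Planck equations. For porous medium equations such as $\partial_tu=\partial^2_{x_1x_1}u^2+\partial^2_{x_2x_2}u^4$, bounded solutions are unique while nonnegative solutions of finite mass are not. Uniqueness comes from the duality with Hamilton--Jacobi--Bellman equations of Alibaud, Endal and Jakobsen, which we use without a Kato inequality. The counterexamples come from convex integration.
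\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

This paper is about whether entropy conditions are needed for nonlinear diffusion equations. For the isotropic equation $\partial_tu=\Delta f(u)$ they are not. Brezis and Crandall \cite{BrCr79} proved that distributional, or \emph{very weak}, solutions are unique in $L^1\cap L^\infty$ for every continuous nondecreasing $f$, however degenerate. For anisotropic diffusions, the well-posedness theory of Chen and Perthame \cite{ChPe03} requires entropy inequalities, an energy estimate and a chain rule. The gap matters in probability, since the densities of a McKean--Vlasov process are a priori nothing more than very weak solutions.

\medskip

The Cauchy problem under study is
\begin{equation}\label{E}
\begin{aligned}
\partial_tu+\diver F(u)=D^2:\cA(u)&\qquad x\in\R^d,\ t>0,\\
u(x,0)=u_0(x)&\qquad x\in\R^d,
\end{aligned}
\end{equation}
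where $D^2:\cA=\sum_{i,j}\partial^2_{x_ix_j}\cA_{ij}$, the matrix $\cA$ is symmetric, and
\begin{equation}\label{H}\tag{H}
F\in W^{1,\infty}_{\rm loc}(\R,\R^d),\qquad\cA\in W^{1,\infty}_{\rm loc}(\R,\R^{d\times d}),\qquad A:=\cA'\geq0\ \text{ a.e.}
\end{equation}
All our counterexamples have the special form
\begin{equation}\label{Ediag}
\partial_tu=\partial^2_{x_1x_1}f_1(u)+\Delta'f_2(u),\qquad\Delta':=\textstyle\sum_{i=2}^d\partial^2_{x_ix_i},\quad d\geq2.
\end{equation}

The theorem of \cite{BrCr79} has been extended to measure data \cite{Pie82}, to nonlocal operators \cite{dTEJ17}, and to equations with drift \cite{BaRo21,BaRo23}. For the porous medium equation, nonnegative very weak solutions are even continuous without being assumed bounded \cite{DaKe93}. In all these works a single scalar nonlinearity stands under a fixed linear operator, which can be inverted. This structure is lost in \eqref{E}. The difference of two solutions solves a Fokker--Planck equation with a measurable diffusion matrix, and for such matrices the linear theory has no uniqueness \cite{Nad97,Saf99}. Barbu and R\"ockner constructed solutions for matrix diffusions, including degenerate ones, and left open whether very weak solutions are unique in $L^\infty\cap C_tL^1_x$; see \cite[Section 3]{BaRo20}. The recent preprint \cite{BaLiRo26} also deals with uniqueness for more general diffusion terms; we have not compared its hypotheses with those of our uniqueness theorem.

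\medskip

We now describe the results informally. The first one answers this question (Theorem \ref{thm:non} and Corollary \ref{cor:L1}):
\begin{quote}
\it There are strictly increasing $f_1,f_2\in C^\infty(\R)$ such that \eqref{Ediag} has infinitely many very weak solutions in $L^\infty\cap C_tL^1_x$, for every nonzero $u_0\in L^1$ with $0\leq u_0\leq\frac12$.
\end{quote}
Call $k\in\R$ a \emph{singular value} unless $A$ is continuous and positive definite near $k$. The above example has just two singular values, and this number is optimal (Theorem \ref{thm:uni} and Corollary \ref{cor:iff}):
\begin{quote}
\it If there is at most one singular value, then every bounded very weak solution of \eqref{E} is continuous for $t>0$ and is the entropy solution.
\end{quote}
Nothing is assumed about the way $A$ degenerates, nor about the sign or integrability of $u$. This covers the anisotropic porous medium equation \cite{SoJi05}, whose singular value is $0$. For that equation, $\infty$ can play the role of the second singular value (Theorem \ref{thm:pme}):
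\begin{quote}
\it If $f_i(u)=u^{m_i}$ with $m_1>1$ and $m_2>m_1+1$, then nonnegative very weak solutions of \eqref{Ediag} with finite mass are not unique, whatever the nonzero datum $0\leq u_0\in L^1\cap L^\infty$.
\end{quote}

\medskip

Our starting point is the nonlinear duality of Alibaud, Endal and Jakobsen \cite{AEJ}. They estimate $|u-v|$ against a weight which solves a Hamilton--Jacobi--Bellman (HJB) equation. Such a weight works for all possible values of the unknown coefficients at once, and it can be mollified by convexity. Entropy conditions enter their argument through the Kato inequality, which is not needed for \emph{ordered} solutions. We therefore apply HJB weights to $l-u$, where the constant $l$ lies just above the local supremum of $u$. If this supremum is a regular value, the coefficients are uniformly elliptic even when $u$ crosses singular values, and we deduce that $u$ is continuous. The same holds for the infimum. A discontinuous solution must thus oscillate between two singular values, and this tells us where to look for counterexamples. The estimates that we get from the weights are versions of classical ones \cite{Kry80,KrSa80,FaSt84,BoKrRo01}.

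The counterexamples use convex integration in the spirit of M\"uller and \v{S}ver\'ak \cite{MuSv03}, with laminates of infinite order as in \cite{AsFaSz08} and shifted grids as in \cite{DLSz10}. The method has been applied to parabolic systems \cite{MuRiSv05}, and recently to nonlinear Fokker--Planck equations \cite{Lu26} and, with separate oscillations in space and in time, to linear parabolic equations \cite{DoLi26}. Equation \eqref{Ediag} is scalar and monotone, and it has no drift and no dependence on $(x,t)$. No two points of the curve $(u,f_1(u),f_2(u))$ are joined by an admissible oscillation. The new point is that such a curve can nevertheless carry laminates.

\medskip

Section \ref{sec:prelim} contains the definitions and the known results that we use. The theorems are stated in Section \ref{sec:main} and proved in Section \ref{sec:proofs}. A standard relaxation lemma is proved in Appendix \ref{app}.

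\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
We write $\R^+=[0,\infty)$, $z=(x,t)$, $Q_r(z)=B_r(x)\times(t-r^2,t+r^2)$ and $Q_r=Q_r(0)$. These cylinders are the balls of the parabolic distance, to which Lebesgue points refer. The symbols $D$ and $D^2$ act in $x$, $\fint$ is a mean value, and $\osc$ is the essential oscillation. The essential envelopes of $u$ are
\[
u^*(z):=\lim_{r\to0^+}\esssup_{Q_r(z)}u\qquad\text{and}\qquad u_*(z):=\lim_{r\to0^+}\essinf_{Q_r(z)}u.
\]

\subsubsection*{Regular and singular values}
A number $k$ is a \emph{regular value} if $\cA$ is $C^1$ near $k$ and $A(k)$ is positive definite. The other numbers form the closed set $Z$ of \emph{singular values}.

\subsection{Very weak and entropy solutions of \eqref{E}}

\begin{definition}[Very weak solutions]
A function $u$ is a very weak solution of \eqref{E} if $u,F(u),\cA(u)\in L^1_{\rm loc}(\R^d\times\R^+)$ and, for all $\phi\in C_c^\infty(\R^d\times\R^+)$,
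\[
\iint\Big(u\,\partial_t\phi+F(u)\cdot D\phi+\tr\big(\cA(u)D^2\phi\big)\Big)\dd x\dd t+\int u_0\,\phi(\cdot,0)\dd x=0.
\]
A local solution in an open set $\Omega\subseteq\R^{d+1}$ is a function $u\in L^\infty(\Omega)$ which satisfies the PDE in $\mathcal D'(\Omega)$.
\end{definition}

For $\beta\in C(\R)$ let $\zeta^\beta(u):=\int_0^u\beta A^{1/2}\dd\xi$. The divergence of a matrix is taken column by column.

\begin{definition}[Entropy solutions]\label{def:ent}
A function $u\in L^\infty(\R^d\times\R^+)\cap C(\R^+;L^1_{\rm loc})$ is an entropy solution of \eqref{E} if there is $V\in L^2_{\rm loc}(\R^d\times\R^+,\R^d)$ such that
\begin{enumerate}[\rm(a)]
\item $\diver\zeta^\beta(u)=\beta(u)V$ for all $\beta\in C(\R)$, and
\item for all convex $\eta\in C^2(\R)$, with $\mathbf q'=\eta'F'$ and $\mathbf r'=\eta'A$, and all $0\leq\phi\in C_c^\infty(\R^d\times\R^+)$,
\[
\iint\Big(\eta(u)\partial_t\phi+\mathbf q(u)\cdot D\phi+\tr\big(\mathbf r(u)D^2\phi\big)\Big)+\int\eta(u_0)\phi(\cdot,0)\geq\iint\eta''(u)|V|^2\phi.
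\]
\end{enumerate}
\end{definition}

\begin{theorem}[Well-posedness]\label{thm:ent}
Assume \eqref{H} and $u_0\in L^\infty(\R^d)$. Then \eqref{E} has a unique entropy solution $u$. It is a very weak solution and $\essinf u_0\leq u\leq\esssup u_0$. If also $u_0\in L^1$, then $u\in C(\R^+;L^1)$ and its mass is constant.
\end{theorem}

See \cite{ChPe03}, and \cite[Section 2.3 and Appendix B]{AEJ} for the $L^\infty$ setting, which is attributed there to Frid.

\subsection{HJB weights and linear estimates}
Given $\kappa\geq1$, let $\cE$ be the set of pairs $(b,a)$ with $b\in\R^d$, $|b|\leq\kappa$, and $a$ symmetric with $\kappa^{-1}I\leq a\leq\kappa I$. We set
\[
\cL_{b,a}\phi:=\partial_t\phi+b\cdot D\phi+\tr(aD^2\phi),\qquad\cL^+\phi:=\sup_{\cE}\cL_{b,a}\phi,\qquad\cL^-\phi:=\inf_{\cE}\cL_{b,a}\phi.
\]

\begin{theorem}[HJB weights]\label{thm:hjb}
Let $0\leq\psi\in C_c^\infty(Q_1)$, and let $\varphi$ be the bounded continuous viscosity solution of
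\[
\cL^+\varphi+\psi=0\quad\text{in }\R^d\times(-5,5),\qquad\varphi(\cdot,5)=0.
\]
Then $0\leq\varphi\leq C(d,\kappa)\|\psi\|_{L^{d+1}}$, and the space-time mollifications satisfy $\cL^+\varphi_\nu+\psi_\nu\leq0$ in $Q_2$ for small $\nu$.
\end{theorem}

Indeed, $\varphi$ is the value function $\sup\mathbb E\int_t^5\psi(X_s,s)\dd s$ over It\^o processes with coefficients in $\cE$ \cite{FlSo93}, and the bound is Krylov's estimate \cite[Chapter 2]{Kry80}. For the mollification, see \cite{BaJa07} or \cite[Section 4.1]{AEJ}.

\begin{theorem}[Linear estimates]\label{thm:lin}
\begin{enumerate}[\rm(a)]
\item Let $A_0$ be a constant positive definite matrix, $1<p<\infty$, and $R,G\in L^p(Q_{1/2})$. Then $\partial_te-\tr(A_0D^2e)=D^2:R+\diver G$ has a solution in $\mathcal D'(Q_{1/2})$ with $\|e\|_{L^p}\leq C(A_0,p)(\|R\|_{L^p}+\|G\|_{L^p})$.
\item Let $(b,a):Q_{1/2}\to\cE$ be measurable, and let $w\geq0$ be a bounded solution of $\partial_tw+\diver(bw)=\diver(aDw)$ in $Q_{1/2}$ with $Dw\in L^2_{\rm loc}$. Then
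\[
\esssup_{Q^-}w\leq C_H(d,\kappa)\essinf_{Q_{1/8}}w,\qquad\text{where }Q^-:=B_{1/4}\times(-\tfrac18,-\tfrac1{16}).
\]
\end{enumerate}
\end{theorem}

Part (a) is the $L^p$ estimate for heat potentials \cite[Chapter IV]{LSU68}, and part (b) is the Harnack inequality \cite{Mos64,ArSe67}.

\section{Main results}\label{sec:main}

\subsection{Nonuniqueness with two singular values}

We consider increasing $f_1,f_2$ with $f_i(0)=0$, of either of the following types:
\begin{align}
&f_i\in C^\infty(\R),\quad f_i'\text{ is bounded},\quad f_i'>0\text{ on }\R\setminus\{0,1\};\label{S}\tag{S}\\
&f_i\in C(\R)\cap C^\infty(\R\setminus\{0,1\}),\quad 0<\inf f_i'\leq\sup f_i'<\infty.\label{U}\tag{U}
\end{align}
In both cases \eqref{Ediag} satisfies \eqref{H} and $Z\subseteq\{0,1\}$.

\begin{theorem}[Nonuniqueness]\label{thm:non}
Let $d\geq2$. For each of the types \eqref{S} and \eqref{U}, there are $f_1,f_2$ of that type and numbers $(s_j)_{j\in\Z}$ in $(0,1)$, accumulating at $0$ and $1$, with the following property.

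Let $v$ be a bounded very weak solution of \eqref{Ediag} which is continuous near some $z_0\in\R^d\times(0,\infty)$, with $v(z_0)=s_j$ for some $j$. Then for every small Euclidean ball $\Omega$ centered at $z_0$, there are infinitely many very weak solutions $u$ such that
\[
u=v\text{ outside }\Omega,\qquad0\leq u\leq1\text{ in }\Omega,\qquad u-v\in C(\R^+;L^1(\R^d)).
\]
\end{theorem}

In particular, the constant solutions $s_j$ have perturbations with compact support in space and time.

\begin{corollary}[Integrable data]\label{cor:L1}
Let $f_1,f_2$ be as above and $0\leq u_0\in L^1(\R^d)$ with $0<\|u_0\|_\infty<1$. Then \eqref{Ediag} has infinitely many very weak solutions $u\in C(\R^+;L^1(\R^d))$ with datum $u_0$, values in $[0,1]$, and constant mass.
\end{corollary}

\begin{proof}
The entropy solution $v$ takes its values in $[0,\|u_0\|_\infty]$, so it is continuous for $t>0$ by Theorem \ref{thm:cont} below. For small $t>0$, $v(\cdot,t)$ is nonzero and integrable. It therefore takes every small positive value, including some $s_j$, and Theorem \ref{thm:non} applies. A compactly supported perturbation which preserves the equation preserves the mass.
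\end{proof}

\begin{remark}
\begin{enumerate}[\rm(a)]
\item In case \eqref{S}, the coefficient $a(u):=\cA(u)/u$ is smooth and bounded, and \eqref{Ediag} is a degenerate Fokker--Planck equation of the kind studied in \cite{BaRo20}. If $\int u_0=1$, the superposition principle \cite{Fig08} turns each of the above solutions into a weak solution of
\[
\mathrm dX_t=\sqrt{2a(u(X_t,t))}\dd B_t,\qquad\mathrm{Law}(X_t)=u(x,t)\dd x.
\]
Uniqueness in law thus fails for this equation, even among solutions with bounded densities.
\item By \cite{BrCr79}, there is no such example if $d=1$ or $f_1=f_2$.
\end{enumerate}
\end{remark}

Theorem \ref{thm:non} is proved in Section \ref{sec:stair}.

\subsection{Uniqueness with one singular value}

The next result locates the possible discontinuities of a very weak solution.

\begin{theorem}[Continuity]\label{thm:cont}
Assume \eqref{H}.
\begin{enumerate}[\rm(a)]
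\item If $u$ is a local solution and $u_*(z)<u^*(z)$, then both $u_*(z)$ and $u^*(z)$ belong to $Z$.
\item Assume that $[m,M]\cap Z$ has at most one point. Then there is a function $\omega$ with $\omega(0^+)=0$ such that
\[
\osc_{Q_{\theta R}(z)}u\leq\omega(\theta)\qquad\forall\theta\in(0,1),
\]
for all $R\leq1$ and all local solutions $u$ in $Q_R(z)$ with values in $[m,M]$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Uniqueness]\label{thm:uni}
Assume \eqref{H} and that $[m,M]\cap Z$ has at most one point. Then every very weak solution of \eqref{E} with values in $[m,M]$ is the entropy solution.
\end{theorem}

\begin{corollary}[Optimality]\label{cor:iff}
Let $d\geq2$ and $Z_0\subseteq\R$. The following assertions are equivalent.
\begin{enumerate}[\rm(I)]
\item Problem \eqref{E} has a unique bounded very weak solution for all $u_0\in L^\infty(\R^d)$ and all $(F,\cA)$ satisfying \eqref{H} with $Z\subseteq Z_0$.
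\item The set $Z_0$ has at most one point.
\end{enumerate}
\end{corollary}

\begin{proof}
Theorems \ref{thm:ent} and \ref{thm:uni} show that (II) implies (I). If $Z_0$ has two points, an affine change of the unknown sends them to $0$ and $1$, and Theorem \ref{thm:non} contradicts (I).
\end{proof}

\begin{remark}
\begin{enumerate}[\rm(a)]
\item Under (II), the weighted $L^1$ contraction of \cite{AEJ} holds for all bounded very weak solutions. In the setting of Theorem \ref{thm:non}, no such estimate can hold.
\item Corollary \ref{cor:iff} is about classes of equations. A particular equation may have many singular values and unique solutions, as in the isotropic case.
\end{enumerate}
\end{remark}

Theorems \ref{thm:cont} and \ref{thm:uni} are proved in Sections \ref{sec:cont} and \ref{sec:uni}.

\subsection{Anisotropic porous medium equations}

For $\partial_tu=\sum_i\partial^2_{x_ix_i}(|u|^{m_i-1}u)$ with all $m_i\geq1$, we have $Z\subseteq\{0\}$. Bounded very weak solutions are therefore unique. Boundedness cannot be dropped, even for nonnegative solutions.

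\begin{theorem}[Unbounded solutions]\label{thm:pme}
Let $d\geq2$ and $f_i(u)=|u|^{m_i-1}u$ with $m_1>1$ and $m_2>m_1+1$. For every nonzero $0\leq u_0\in L^1\cap L^\infty(\R^d)$, Equation \eqref{Ediag} has infinitely many very weak solutions $u\geq0$ with datum $u_0$ such that
\[
u^{m_2}\in L^1(\R^d\times(0,T))\quad\forall T>0,\qquad\int u(x,t)\dd x=\int u_0\dd x\quad\text{for a.e. }t.
\]
\end{theorem}

We do not know what happens when $m_1<m_2\leq m_1+1$. The proof is in Section \ref{sec:pme}.

\section{Proofs}\label{sec:proofs}

Sections \ref{sec:dual}--\ref{sec:uni} treat continuity and uniqueness. Sections \ref{sec:ci}--\ref{sec:pme} contain the counterexamples and can be read first.

\subsection{Duality for nonnegative solutions}\label{sec:dual}

Let $\sP(\Omega)$ be the set of all $0\leq w\in L^\infty(\Omega)$ such that
\[
\partial_tw+\diver(bw)=D^2:(aw)\quad\text{in }\mathcal D'(\Omega)
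\]
for some measurable $(b,a):\Omega\to\cE$. This class is preserved by the zoom $w(x_0+rx,t_0+r^2t)$ if $r\leq1$, so we state the lemmas at unit scale. In a cylinder we take $w$ weakly-$\star$ continuous in time. Since $w\geq0$, we have the dual inequalities
\begin{equation}\label{dual}
\int w\,\cL^-\phi\dd x\leq\frac{\mathrm d}{\mathrm dt}\int w\phi\dd x\leq\int w\,\cL^+\phi\dd x
\end{equation}
for all $\phi\in C^2$ with compact support in $x$. We fix exponents $1<p<p_*:=(d+1)/d$. The constants of this subsection may depend on $d$, $\kappa$ and $p$.

\begin{lemma}\label{lem:rh}
If $w\in\sP(Q_2)$, then $\big(\fint_{Q_1}w^{p_*}\big)^{1/p_*}\leq C\fint_{Q_2}w$.
\end{lemma}

\begin{proof}
Take $\psi$ and $\varphi$ as in Theorem \ref{thm:hjb} with $\|\psi\|_{L^{d+1}}=1/C(d,\kappa)$, so that $0\leq\varphi\leq1$. Let $\chi\in C_c^\infty(Q_2)$ equal $1$ on $Q_1$, and set $\phi:=\chi^2(4\varphi_\nu-\varphi_\nu^2)$. For $(b,a)\in\cE$,
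\begin{align*}
\cL_{b,a}\phi={}&\chi^2(4-2\varphi_\nu)\cL_{b,a}\varphi_\nu-2\chi^2aD\varphi_\nu\cdot D\varphi_\nu\\
&+4\chi(4-2\varphi_\nu)aD\chi\cdot D\varphi_\nu+(4\varphi_\nu-\varphi_\nu^2)\cL_{b,a}\chi^2.
\end{align*}
The second term absorbs the third up to a constant, so $\cL^+\phi\leq-2\chi^2\psi_\nu+C$. Integrating \eqref{dual} in time and letting $\nu\to0^+$, we get $\iint w\psi\leq C\iint_{Q_2}w$. Now take the supremum in $\psi$.
\end{proof}

Two more weights show that smallness spreads from $Q^-$ to the whole of $Q_2$.

\begin{lemma}\label{lem:spread}
For all $\delta,K>0$ there are $L\geq2$ and $\mu>0$ such that, if $w\in\sP(Q_L)$, $w\leq K$ in $Q_L$ and $w\leq\mu$ in $Q^-$, then $\fint_{Q_2}w\leq\delta$.
\end{lemma}

\begin{proof}
Let $R\geq4$ and $L=3R$. Let $\varrho(t)$ be affine with $\varrho(-4)=2R$ and $\varrho(-\frac1{10})=\frac14$. For $-4\leq t\leq-\frac1{10}$, set $h:=(\varrho^2-|x|^2)^+$ and $\phi:=e^{Nt}h^3$. Since $|x|^2\geq\frac1{16}-h$,
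\[
\cL^-\phi\geq e^{Nt}h\Big(Nh^2-C_Rh+\frac{24}\kappa\big(\tfrac1{16}-h\big)\Big)\geq0
\]
if $N=N(R)$ is large. Then \eqref{dual} gives $\int_{B_R}w(x,-4)\dd x\leq C_R\,\mu$.

Next take $\phi:=e^{-\sqrt{1+|x|^2}}\chi(x/R)$, where $0\leq\chi\in C_c^\infty(B_1)$ equals $1$ on $B_{1/2}$. We have $\cL^+\phi\leq C\phi+Ce^{-|x|}\mathbf 1_{R/2<|x|<R}$ with $C$ independent of $R$. By \eqref{dual} and Gronwall's lemma on $(-4,4)$,
\[
\fint_{Q_2}w\leq C\int_{B_R}w(x,-4)\dd x+CKe^{-R/4}\leq C_R\,\mu+CKe^{-R/4}.
\]
Choose first $R$ and then $\mu$.
\end{proof}

When the mean is small, large values are negligible compared with the mean oscillation.

\begin{lemma}\label{lem:sparse}
For all $\gamma,\veps>0$ there is $\delta>0$ such that, if $w\in\sP(Q_1)$ and $\bar w:=\fint_{Q_1}w\leq\delta$, then
\[
|\{w>\gamma\}\cap Q_{1/2}|\leq\veps\iint_{Q_1}|w-\bar w|^p.
\]
\end{lemma}

\begin{proof}
Let $s:=2\cdot20^{d+2}\delta$, with $\delta$ so small that $s<\gamma$. Let $z\in Q_{1/2}$ be a Lebesgue point with $w(z)>\gamma$. The function $\rho\mapsto\fint_{Q_\rho(z)}w$ is continuous on $(0,\frac12]$, larger than $s$ near $0$, and smaller than $s$ on $[\frac1{20},\frac12]$. Let $\rho<\frac1{20}$ be the largest radius where it equals $s$. Then $\fint_{Q_{10\rho}(z)}w\leq s$, and Lemma \ref{lem:rh} gives
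\[
|\{w>\gamma\}\cap Q_{5\rho}(z)|\leq C(s/\gamma)^{p_*}|Q_\rho|\leq C\gamma^{-p_*}s^{p_*-p}\iint_{Q_\rho(z)}|w-\bar w|^p.
\]
The last step uses Jensen's inequality and $\bar w\leq s/2$. By Vitali's lemma, there is a disjoint family of such $Q_\rho(z)$ for which the $Q_{5\rho}(z)$ cover almost all of $\{w>\gamma\}\cap Q_{1/2}$. Sum over it and take $\delta$ small.
\end{proof}

\subsection{Continuity: Proof of Theorem \ref{thm:cont}}\label{sec:cont}

We fix $m<M$ and a regular value $k\in[m,M]$. Constants may now depend on $F$, $\cA$, $m$, $M$ and $k$. Let $A_0:=A(k)$, and choose $\gamma_0\leq1$ such that $A$ is continuous and $A\geq A_0/2$ on $[k-\gamma_0,k+\gamma_0]$. For $\gamma\leq\gamma_0$ set
\[
\varpi(\gamma):=\max_{|\xi-k|\leq\gamma}|A(\xi)-A_0|.
\]

Here is the link with Section \ref{sec:dual}. Let $u$ be a local solution in $\Omega$ such that
\begin{equation}\label{order}
m\leq u\leq l\quad\text{for a constant }l\in[k,k+\gamma],\qquad\text{and set }w:=l-u.
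\end{equation}
Then $0\leq w\leq K:=M-m+1$. Let $(b,a)$ be the mean of $(F',A)$ over $[u,l]$, and $(0,A_0)$ where $u=l$. We have $\partial_tw+\diver(bw)=D^2:(aw)$. A proportion at least $\gamma_0/K$ of $[u,l]$ lies in $[k-\gamma_0,k+\gamma_0]$, so $a\geq\gamma_0A_0/(2K)$. Hence $w\in\sP(\Omega)$ for some $\kappa$ independent of $u$, $l$ and $\gamma$.

\begin{lemma}\label{lem:H1}
If $\gamma$ is small enough, every local solution with values in $[k-\gamma,k+\gamma]$ satisfies $Du\in L^2_{\rm loc}$.
\end{lemma}

\begin{proof}
Let $\chi$ be a test function, $U:=\chi u$ and $R(u):=\cA(u)-uA_0$. Then
\[
\partial_tU+U-\tr(A_0D^2U)=D^2:(\chi R(u))+\diver G+g\quad\text{in }\R^{d+1},
\]
where $G$ and $g$ are bounded with compact support. Let $\delta_h$ be the difference operator of small step $h$ in $x$. By Plancherel's theorem and $|e^{ih\cdot\xi}-1|\leq|h||\xi|$,
\[
\|\delta_hU\|_{L^2}\leq C\|\delta_h(\chi R(u))\|_{L^2}+C_\chi|h|\leq C\varpi(\gamma)\|\delta_hU\|_{L^2}+C'_\chi|h|,
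\]
where $C$ depends only on $A_0$. It suffices that $C\varpi(\gamma)\leq\frac12$.
\end{proof}

\begin{lemma}\label{lem:eps}
There are $\gamma,\bar\delta,\bar r\in(0,1)$ and $C_1$, with $\gamma$ as in Lemma \ref{lem:H1}, such that the following holds. If $u$ is a local solution in $Q_r(z)$ satisfying \eqref{order}, $r\leq\bar r$ and $\fint_{Q_r(z)}w\leq\bar\delta$, then
\[
\esssup_{Q_{r/2}(z)}w\leq C_1\fint_{Q_r(z)}w.
\]
\end{lemma}

\begin{proof}
Fix $y\in Q_{r/2}(z)$. For $\rho\leq r/4$, let $w_\rho$ be the mean of $w$ over $Q_\rho(y)$ and $E(\rho):=(\fint_{Q_\rho(y)}|w-w_\rho|^p)^{1/p}$. We claim that, for suitable $\theta,\gamma,\bar r,\delta$,
\begin{equation}\label{decay}
w_\rho\leq\delta\quad\Longrightarrow\quad E(\theta\rho)\leq\tfrac12E(\rho).
\end{equation}
Given $\gamma$ and $\veps$, take $\delta\leq\gamma$ from Lemma \ref{lem:sparse}. Zoom $Q_\rho(y)$ to $Q_1$ and set $c:=l-w_\rho\in[k-\gamma,k+\gamma]$. Then $u-c$ solves the equation of Theorem \ref{thm:lin}(a) with
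\[
R=\cA(u)-\cA(c)-(u-c)A_0\qquad\text{and}\qquad G=\rho\,(F(c)-F(u)).
\]
We have $|R|\leq\varpi(\gamma)|u-c|+C\mathbf 1_{w>\gamma}$ and $|G|\leq C\bar r|u-c|$. By Lemma \ref{lem:sparse}, the solution $e$ given by Theorem \ref{thm:lin}(a) satisfies
\[
\|e\|_{L^p(Q_{1/2})}\leq\tau E(\rho),\qquad\tau:=C\big(\varpi(\gamma)+\veps^{1/p}+\bar r\big).
\]
The function $u-c-e$ solves the homogeneous equation with constant coefficients. If $\tau\leq1$ and $\theta\leq\frac14$, its oscillation on $Q_\theta$ is thus at most $C\theta E(\rho)$. Therefore
\[
E(\theta\rho)\leq C\big(\theta+\theta^{-(d+2)/p}\tau\big)E(\rho).
\]
We get \eqref{decay} by choosing first $\theta$ and then $\gamma,\veps,\bar r$.

Now let $\rho_n:=\theta^nr/4$ and $\bar w:=\fint_{Q_r(z)}w$. Lemma \ref{lem:rh} gives $w_{\rho_0}+E(\rho_0)\leq C\bar w$, and we always have $|w_{\rho_{n+1}}-w_{\rho_n}|\leq\theta^{-d-2}E(\rho_n)$. Set $C_1:=C(1+2\theta^{-d-2})$ and $\bar\delta:=\delta/C_1$. By induction, \eqref{decay} yields $E(\rho_n)\leq2^{-n}C\bar w$ and $w_{\rho_n}\leq C_1\bar w\leq\delta$ for all $n$. Let $n\to\infty$ at the Lebesgue points $y$.
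\end{proof}

The next result says that a solution which almost touches a regular value from below is almost constant nearby.

\begin{proposition}\label{prop:touch}
For every $\beta>0$ there are $\veps,\theta\in(0,1)$ such that the following holds. If $R\leq\bar r$ and $u$ is a local solution in $Q_R(z_0)$ with
\[
m\leq u\leq k+\veps\qquad\text{and}\qquad\esssup_{Q_{\theta R}(z_0)}u>k-\veps,
\]
then $u\geq k-\beta$ a.e. in $Q_{\theta R}(z_0)$.
\end{proposition}

\begin{proof}
We may assume $\beta\leq\gamma$. Let $\delta:=\min\{\bar\delta,\beta/C_1\}$, and take $L$ and $\mu$ from Lemma \ref{lem:spread}. Set $\theta:=1/(8L)$ and choose $\veps\leq\gamma$ with $2\veps\leq\delta$ and $2C_H\veps\leq\mu$. The function $w:=k+\veps-u$ has a Lebesgue point $z\in Q_{\theta R}(z_0)$ with $w(z)<2\veps$. Let $r_n:=2^{-n}R/(2L)$, so that $Q_{Lr_n}(z)\subseteq Q_R(z_0)$. We prove by downward induction that
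\begin{equation}\label{good}
\fint_{Q_{r_n}(z)}w\leq\delta\qquad\forall n\geq0.
\end{equation}
This is true for large $n$. If it holds for some $n\geq1$, then $w\leq\beta\leq\gamma$ in $Q_{r_n/2}(z)$ by Lemma \ref{lem:eps}. In that cylinder, Lemma \ref{lem:H1} shows that $Dw\in L^2_{\rm loc}$ and
\[
\partial_tw+\diver(bw)=\diver(A(u)Dw).
\]
Zoom $Q_{r_n}(z)$ to $Q_1$. The Harnack inequality gives $w\leq2C_H\veps\leq\mu$ in $Q^-$, and Lemma \ref{lem:spread} gives \eqref{good} for $n-1$.

Finally, \eqref{good} for $n=0$ and Lemma \ref{lem:eps} imply that $w\leq\beta$ in $Q_{r_0/2}(z)$, which contains $Q_{\theta R}(z_0)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cont}]
The function $-u$ solves an equation of the same type, so suprema and infima play the same role.

(a) If $k=u^*(z)$ is regular, Proposition \ref{prop:touch} applies for every $\beta$ once $R$ is small. Hence $u_*(z)=k$.

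(b) If the claim fails, there are $\beta>0$, $\theta_n\to0$, $R_n\leq1$, and local solutions $u_n$ in $Q_{R_n}$ with values in $[m,M]$, such that $\osc_{Q_{\theta_nR_n}}u_n\geq2\beta$. Along a subsequence, the essential supremum and infimum of $u_n$ on $Q_{2^{-j}R_n}$ converge for each $j$, say to $k_j$ and $k_j'$. Then $k_j\downarrow k$ and $k'_j\uparrow k'$ with $k-k'\geq2\beta$. One of these limits is regular, say $k$. Take $\veps$ and $\theta$ from Proposition \ref{prop:touch}, and $j$ such that $2^{-j}\leq\bar r$ and $k_j<k+\veps$. For large $n$, the proposition applies to $u_n$ with $R=2^{-j}R_n$. It gives $k'\geq k-\beta$, a contradiction.
\end{proof}

\subsection{Uniqueness: Proof of Theorem \ref{thm:uni}}\label{sec:uni}

Let $u$ be a very weak solution with values in $[m,M]$. It attains $u_0$ weakly-$\star$, so $m\leq u_0\leq M$. By Theorem \ref{thm:cont}, we can assume that $u$ is continuous for $t>0$. Let $k_0$ be such that $[m,M]\cap Z\subseteq\{k_0\}$.

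\medskip
\noindent{\bf 1)} {\it If $u(\cdot,t)\to u_0$ in $L^1_{\rm loc}$ as $t\to0^+$, then $u$ is the entropy solution.}

\smallskip\noindent
The set $\mathcal O:=\{t>0,\ u\neq k_0\}$ is open, and $Du\in L^2_{\rm loc}(\mathcal O)$ by Lemma \ref{lem:H1}. Let $V:=A(u)^{1/2}Du$ in $\mathcal O$ and $V:=0$ elsewhere. In $\mathcal D'(\mathcal O)$ we have
\begin{equation}\label{ident}
\diver\zeta^\beta(u)=\beta(u)V,\qquad\partial_t\eta(u)+\diver\mathbf q(u)-D^2:\mathbf r(u)=-\eta''(u)|V|^2.
\end{equation}
The first identity is the Sobolev chain rule. For the second, mollify the equation $\partial_tu=\diver(A(u)Du-F(u))$, multiply by $\eta'(u_\nu)$, and pass to the limit in $L^2_{\rm loc}$.

If $\beta$ and $\eta''$ vanish near $k_0$, then \eqref{ident} also holds near $\{u=k_0\}$, where the first identity is trivial and the second is a multiple of the PDE. It therefore holds in $\R^d\times(0,\infty)$. In general, we apply this to $\chi_n\beta$ and $\chi_n\eta''$, where the $\chi_n\geq0$ are continuous, vanish near $k_0$, and increase to $\mathbf 1_{\R\setminus\{k_0\}}$. Monotone convergence gives the second identity in $\R^d\times(0,\infty)$ for every convex $\eta\in C^2$.

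A cutoff in time and the strong initial trace then give Definition \ref{def:ent}(b). The choice $\eta(u)=u^2$ shows that $V\in L^2_{\rm loc}(\R^d\times\R^+)$, and Definition \ref{def:ent}(a) follows by dominated convergence.

\medskip
\noindent{\bf 2)} {\it The initial trace is strong.}

\smallskip\noindent
Let $x_0$ be a Lebesgue point of $u_0$, $c:=u_0(x_0)$, and $u_r(x,t):=u(x_0+rx,r^2t)$. By Theorem \ref{thm:cont}(b), every sequence $r\to0^+$ has a subsequence along which $u_r$ converges locally uniformly in $\R^d\times(0,\infty)$. The limit $v$ is a very weak solution of \eqref{E} with $F=0$ and constant datum $c$.

Extended by $c$ for $t<0$, $v$ is a local solution in $\R^{d+1}$ with values in $[m,M]$. By Theorem \ref{thm:cont}, it is continuous across $t=0$. By Step 1 it is the entropy solution, so $v\equiv c$. Hence $u(x_0,r^2)=u_r(0,1)\to u_0(x_0)$. This holds for a.e. $x_0$, and dominated convergence completes the proof.\qed

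\subsection{A convex integration criterion}\label{sec:ci}

Let $I$ be $(0,1)$ or $(0,\infty)$, and let $f_1,f_2$ be continuous and strictly increasing on $\bar I$ with $f_i(0)=0$. We split \eqref{Ediag} into the linear equation
\begin{equation}\label{lin}
\partial_ts=\partial^2_{x_1x_1}p+\Delta'q
\end{equation}
for a field $Y=(s,p,q)$, and the constraint $Y\in\bar\Gamma$, where
\[
\Gamma:=\{(s,f_1(s),f_2(s)):s\in I\}.
\]
From now on $|\cdot|$ is the $\ell^1$ norm of $\R^3$, which is linear on the positive octant. Equation \eqref{lin} allows oscillations in the directions of the cone
\[
\Lambda:=\{s=0\}\cup\{pq\leq0\},
\]
in time for the first set and in space for the second. This cone is the union of $\Lambda^\circ:=\{pq<0\}$ and the three coordinate planes.

\begin{definition}\label{def:abs}
Given $\cV\subseteq(0,\infty)^3$, consider the combinations
\begin{equation}\label{comb}
P=\lambda P'+(1-\lambda)X,\qquad0<\lambda\leq1,\quad P'\in\cV,\quad X\in\cV\cup\Gamma,\quad P'-X\in\Lambda.
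\end{equation}
\begin{enumerate}[\rm(a)]
\item The set $\cV$ is stable if it contains all these points $P$.
\item A stable set is absorbing if $h=0$ is the only function on $\cV$ such that $0\leq h\leq|\cdot|$ and, for all combinations \eqref{comb},
\begin{equation}\label{sub}
\begin{cases}
h(P)\leq\lambda h(P')+(1-\lambda)h(X)&\text{if }X\in\cV,\\
h(P)\leq\lambda h(P')&\text{if }X\in\Gamma.
\end{cases}
\end{equation}
\end{enumerate}
We denote by $\cV(U)$ the smallest stable set containing $U\subseteq(0,\infty)^3$.
\end{definition}

\begin{lemma}\label{lem:open}
If $\cV$ is open and $P$ is as in \eqref{comb}, then every $\tilde P$ near $P$ is such a combination, with the same $\lambda$ and with $(\tilde P',\tilde X)\to(P',X)$ as $\tilde P\to P$. We can take $\tilde X\in\Gamma$ if $X\in\Gamma$. Moreover, $\cV(U)$ is open if $U$ is open.
\end{lemma}

\begin{proof}
If $X\notin\Gamma$, take $\tilde X=X+\tilde P-P$. If $X\in\Gamma$ and $P-X\in\Lambda^\circ$, take $\tilde X=X$. Otherwise $P$ and $X$ share a coordinate, and we take the point $\tilde X\in\Gamma$ which shares this coordinate with $\tilde P$. In each case set $\tilde P':=\tilde X+(\tilde P-\tilde X)/\lambda$. It follows that the interior of a stable set is stable, which gives the last claim.
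\end{proof}

Let $\sC:=(0,1)^{d+1}$, and let $\sW$ be the set of solutions $W\in C_c^\infty(\sC,\R^3)$ of \eqref{lin}. Testing with $t$, $x_1^2$ and $x_2^2$ shows that compactly supported solutions have zero mean. A \emph{box} is an image of $\sC$ under a map $(x,t)\mapsto z+(rx,r^2t)$. This map carries $W\in\sW$ to a solution supported in the box, which we call a \emph{copy} of $W$.

\begin{lemma}[Relaxation]\label{lem:relax}
Let $\cV$ be open and stable, and let $\psi:\cV\to\R^+$ be upper semicontinuous. Then
\[
\psi^\flat(P):=\inf\Big\{\int_\sC\psi(P+W):W\in\sW,\ P+W\text{ takes its values in }\cV\Big\}
\]
satisfies $\psi^\flat\leq\psi$ and is convex on each segment of $\cV$ with direction in $\Lambda$.
\end{lemma}

The proof is in Appendix \ref{app}. Here is the criterion.

\begin{proposition}\label{prop:ci}
Let $\cV$ be open, stable and absorbing, $\Omega\subset\R^{d+1}$ an open Euclidean ball, and $Y_0\in C(\bar\Omega,\cV)$. Then there is a sequence of solutions $W\in C(\R;L^1(\R^d,\R^3))$ of \eqref{lin}, tending to $0$ in $\mathcal D'(\R^{d+1})$, such that $W=0$ outside $\Omega$ and $Y_0+W\in\bar\Gamma$ a.e. in $\Omega$.
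\end{proposition}

\begin{proof}
\noindent{\bf 1)} {\it Constant states.} Let $e(P)$ be the infimum of $|P|$ and of all the numbers $\lambda(|P'|+|X|)$, over the combinations \eqref{comb} with $X\in\Gamma$. Then $e\geq\dist(\cdot,\bar\Gamma)$, and $e$ is upper semicontinuous on $\cV$ by Lemma \ref{lem:open}. It tends to $0$ at $X$ along each such segment $[P',X)$. By Lemma \ref{lem:relax}, $e^\flat$ therefore satisfies \eqref{sub}, so $e^\flat=0$.

Fix $P\in\cV$ and let $\psi:=|\cdot-P|+10e$. If $W\in\sW$ and $P'+W$ has values in $\cV$, then $\int|W|\leq\int|P'+W|+|P'|=2|P'|$. Since $e^\flat=0$, we get
\[
\psi^\flat(P')\leq|P'-P|+2|P'|\qquad\forall P'\in\cV.
\]
In particular $\psi^\flat(P)\leq2|P|$. For a combination \eqref{comb} with $X\in\Gamma$, convexity on $[P',X)$ gives
\[
\psi^\flat(P)\leq\lambda\psi^\flat(P')+(1-\lambda)|X-P|\leq2\lambda|P'|+2\lambda|P'-X|\leq4\lambda(|P'|+|X|).
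\]
We have shown that
\begin{equation}\label{const}
\inf_W\int_\sC\big(|W|+10e(P+W)\big)\leq4e(P)\qquad\forall P\in\cV.
\end{equation}

\medskip
\noindent{\bf 2)} {\it A perturbation which works at all times.} Let $\Omega_t$ be the section of $\Omega$ at time $t$. Assume that $Y\in C(\bar\Omega,\cV)$ and $\int_{\Omega_t}e(Y)\dd x<\delta$ for all $t$. We claim that there is a finite sum $W$ of copies, on disjoint and arbitrarily small boxes in $\Omega$, such that $Y+W$ has values in $\cV$ and
\begin{equation}\label{slice}
\int_{\Omega_t}\big(|W|+10e(Y+W)\big)\dd x<5\delta\qquad\forall t.
\end{equation}

The function $e(Y)$ is a strictly decreasing limit of continuous functions. By compactness in $t$, there is thus $G\in C(\bar\Omega)$ with $G>e(Y)$ and $\int_{\Omega_t}G\dd x<\delta$ for all $t$. For each $z\in\bar\Omega$, \eqref{const} and the same approximation give $W_z\in\sW$ and $\Phi_z\in C(\bar\sC)$ such that, for $z'=z$,
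\[
Y(z')+W_z\in\cV\ \text{ and }\ |W_z|+10e(Y(z')+W_z)<\Phi_z\ \text{ on }\bar\sC,\qquad\int_\sC\Phi_z<4G(z').
\]
By upper semicontinuity and compactness, this remains true for all $z'\in\bar\Omega$ in some open Euclidean ball around $z$. Finitely many of these balls $N_j$ cover $\bar\Omega$. Denote the associated functions by $W_j$ and $\Phi_j$, and set $E_j:=(\Omega\cap N_j)\setminus\bigcup_{i<j}\bar N_i$.

For a large integer $n$ and $r=n^{-2}$, tile $\R^{d+1}$ with the shifted boxes
\[
r\big(i+(0,1)^d\big)\times r^2\big(l+\tfrac{i_1}n+(0,1)\big),\qquad i\in\Z^d,\ l\in\Z.
\]
We define $W$ by putting a copy of $W_j$ in each box whose closure lies in $E_j$. The integrand of \eqref{slice} is then bounded independently of $n$.

Fix $t$. For each $i$, select a box whose closure meets time $t$, and group the selected boxes into rows of $n$ consecutive values of $i_1$. The boxes of a row are cut by time $t$ at $n$ relative heights which are equally spaced modulo $1$. If the closed row lies in $E_j$, the mean of the integrand over its section is therefore bounded by a Riemann sum for $\int_\sC\Phi_j$, and so by the mean of $4G$ plus $o(1)$. The other rows that meet $\Omega$ lie within a distance $O(1/n)$ of the spheres $\partial\Omega$ and $\partial N_j$, so their sections have total measure $o(1)$. Both errors are uniform in $t$. The integral in \eqref{slice} is thus at most $4\delta+o(1)$, which proves the claim.

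\medskip
\noindent{\bf 3)} {\it Iteration.} Let $\delta_0>\sup_t\int_{\Omega_t}e(Y_0)\dd x$ and $\veps>0$. Step 2, with boxes of diameter at most $\veps$, produces fields $Y_{n+1}=Y_n+W^n$ such that, for all $t$,
\[
\int_{\Omega_t}e(Y_n)\dd x<2^{-n}\delta_0\qquad\text{and}\qquad\|W^n(\cdot,t)\|_{L^1}\leq5\cdot2^{-n}\delta_0.
\]
The series $W:=\sum_nW^n$ converges in $C(\R;L^1)$ and solves \eqref{lin}. Since $e\geq\dist(\cdot,\bar\Gamma)$, we have $Y_0+W\in\bar\Gamma$ a.e. in $\Omega$. Each copy has zero mean, so $|\iint W\phi|\leq C\delta_0\veps\,\mathrm{Lip}(\phi)$ for all test functions $\phi$. Let $\veps\to0^+$.
\end{proof}

\subsection{Staircases: Proof of Theorem \ref{thm:non}}\label{sec:stair}

We build a strictly increasing curve which looks locally like a periodic staircase, with steps that shrink slowly towards both ends.

\medskip
\noindent{\bf 1)} {\it The nonlinearities.}

\smallskip\noindent
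Let $\Sigma(s,p,q):=(s,q,p)$ and $\Theta P:=(1,1,0)+\Sigma P$. Define vertices by $X_{i+2}=\Theta X_i$ for $i\in\Z$, with
\[
X_0=(0,0,0),\quad X_1=(1,0,0),\quad X_2=(1,1,0),\quad X_3=(2,1,0).
\]
Take $0\leq\chi\in C_c^\infty((0,1))$, symmetric about $\frac12$ and with integral $1$. Let $\gamma:\R\to\R^3$ satisfy $\gamma(i)=X_i$ and $\gamma'(\tau)=\chi(\tau-i)(X_{i+1}-X_i)$ on $[i,i+1]$. Then $\gamma'$ is smooth with nonnegative components, and $\gamma'(\tau+2)=\Sigma\gamma'(\tau)$. Set $O:=\gamma(\frac32)=(1,\frac12,0)$.

Let $\alpha(\tau):=1/(1+\tau^2)$. Take $\beta:=\alpha$ in case \eqref{U} and $\beta:=1/\cosh$ in case \eqref{S}. For a large $N$, define $T_N(\tau):=c_N\diag(\alpha,\beta,\beta)(\tau/N)$ and
\[
\Gamma_N(\tau):=\int_{-\infty}^\tau T_N(\sigma)\Big(\gamma'(\sigma)+\frac1N(1,1,1)\Big)\dd\sigma.
\]
We choose $c_N>0$ so that the first component $s(\tau)$ tends to $1$ at $+\infty$. It is then a diffeomorphism from $\R$ onto $(0,1)$, and the formula $\Gamma_N=(s,f_1(s),f_2(s))$ defines $f_1$ and $f_2$ on $[0,1]$. There are smooth, positive and periodic functions $\pi_0,\pi_1,\pi_2$ such that
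\[
f_i'(s(\tau))=\frac\beta\alpha\Big(\frac\tau N\Big)\pi_i(\tau)\qquad\text{and}\qquad\frac{\mathrm d}{\mathrm ds}=\Big(1+\frac{\tau^2}{N^2}\Big)\pi_0(\tau)\frac{\mathrm d}{\mathrm d\tau}.
\]
If $\beta=\alpha$, the $f_i'$ lie between two positive constants. If $\beta=1/\cosh$, each derivative of $f_i$ is bounded by a polynomial in $|\tau|$ times $e^{-|\tau|/N}$, so it tends to $0$ at $s=0$ and $s=1$. In both cases, the $f_i$ extend to $\R$ as functions of the required type.

\medskip
\noindent{\bf 2)} {\it A limiting set.}

\smallskip\noindent
For $j\in\Z$, let $\Psi_jP:=\Gamma_N(2j)+T_N(2j)\Sigma^jP$. These affine maps preserve the componentwise order, and their linear parts preserve $\Lambda$ and $\Lambda^\circ$. We have
\[
\Psi_j^{-1}\Gamma_N(2j+\tau)=\int_0^\tau T_N(2j)^{-1}T_N(2j+\sigma)\Big(\gamma'(\sigma)+\frac1N(1,1,1)\Big)\dd\sigma.
\]
Since $|\alpha'|\leq\alpha$ and $|\beta'|\leq\beta$, it follows that for each $\tau$,
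\begin{equation}\label{conv}
\Psi_j^{-1}\Gamma_N(2j+\tau)\to\gamma(\tau)\quad\text{and}\quad\Psi_j^{-1}\Psi_{j\pm1}\to\Theta^{\pm1}\quad\text{as }N\to\infty,\text{ uniformly in }j.
\end{equation}
Let $c:=1/400$ and consider the cubes
\[
\mathcal K:=O+[-c,c]^3\qquad\text{and}\qquad\mathcal B:=O+(-\tfrac c{20},\tfrac c{20})^3.
\]
For large $N$, the points of $\Psi_j\mathcal B$ lie above $\Gamma_N(2j-4)$, by \eqref{conv} and $\gamma(-4)=(-2,-1,-1)$. They are thus in $(0,\infty)^3$, and we can define $\cV_N:=\cV(\bigcup_j\Psi_j\mathcal B)$ relative to the curve $\Gamma=\Gamma_N(\R)$. This set is open. It is bounded, since it lies in the convex hull of $\Gamma$ and the sets $\Psi_j\mathcal B$.

Let $\cV_\infty$ be the set of points which have a neighborhood contained in $\Psi_j^{-1}\cV_N$ for all $j$ and all large $N$. It has the following properties.
\begin{enumerate}[(i)]
\item It is open, it contains $\mathcal B$, and $\Theta\cV_\infty=\cV_\infty$.
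\item It is convex in each plane where one coordinate is constant.
\item If $P\in\cV_\infty$ and $P-X_i\in\Lambda^\circ$, then $[P,X_i)\subset\cV_\infty$.
\end{enumerate}
Property (i) follows from \eqref{conv}. For (ii), apply stability to the small translates of a segment. For (iii), let $B$ be a small ball around $P$ and $X:=\Psi_j^{-1}\Gamma_N(2j+i)$. For large $N$ and $0<\lambda\leq1$, stability gives $\lambda B+(1-\lambda)X\subset\Psi_j^{-1}\cV_N$, and $X\to X_i$ uniformly in $j$.

\medskip
\noindent{\bf 3)} {\it The small cube generates the large one: $\mathcal K\subset\cV_\infty$.}

\smallskip\noindent
Let $\mathcal D:=\{q=0,\ 0<p<1,\ p<s<p+1\}$. This is the relatively open parallelogram with vertices $X_0,\dots,X_3$. The set $\mathcal C:=\mathcal D\cap\cV_\infty$ is convex and relatively open, and it contains $O$. We first prove that $\mathcal C=\mathcal D$.

Let $X$ be $X_2$ or $X_3$, and $\mathbf e:=(0,0,1)$. The set $\mathcal C_X:=\bigcup_{P\in\mathcal C}[P,X)$ is a convex and relatively open subset of $\mathcal D$. If $P\in\mathcal C$ and $\veps>0$ is small, then $P+\veps\mathbf e\in\cV_\infty$ and $P+\veps\mathbf e-X\in\Lambda^\circ$. By (iii), each $P''\in\mathcal C_X$ therefore satisfies $P''+\veps\mathbf e\in\cV_\infty$ for all small $\veps>0$.

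Now let $P\in\mathcal C$ and $P'\in\mathcal C_X$ lie on a line parallel to the $s$-axis or the $p$-axis. Take $P''\in\mathcal C_X$ on this line, slightly beyond $P'$. For small $\veps_1,\veps_2>0$, the points $P-\veps_1\mathbf e$ and $P''+\veps_2\mathbf e$ belong to $\cV_\infty$ and share a coordinate. For the right ratio $\veps_1/\veps_2$, the segment between them passes through $P'$. So $P'\in\mathcal C$ by (ii).

Any two points of $\mathcal C_X$ are joined in $\mathcal C_X$ by a polygonal path with sides parallel to the axes. Hence $\mathcal C_X=\mathcal C$ and $X\in\bar{\mathcal C}$. The same argument, with $-\mathbf e$ instead of $\mathbf e$, applies to $X_0$ and $X_1$. By convexity, $\mathcal C=\mathcal D$.

By (i), $\cV_\infty$ also contains the points $(\frac54,1,\frac18)\in\Theta\mathcal D$ and $(\frac34,0,-\frac18)\in\Theta^{-1}\mathcal D$. Joining them to $\mathcal D$ in the planes $s=\frac54$ and $s=\frac34$, we find that
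\[
(\tfrac54,p,q)\in\cV_\infty\quad\text{and}\quad(\tfrac34,p,-q)\in\cV_\infty\qquad\text{if }|p-\tfrac12|\leq4c\text{ and }0\leq q\leq4c.
\]
Convexity in the planes where $p$ is constant now gives $\mathcal K\subset\cV_\infty$.

\medskip
\noindent{\bf 4)} {\it An absorbing set.}

\smallskip\noindent
By the compactness of $\mathcal K$ and \eqref{conv}, we can fix $N$ such that $\cV:=\cV_N$ satisfies
\[
\Psi_j\mathcal K\subset\cV\qquad\text{and}\qquad O_j:=\Gamma_N(2j+\tfrac32)\in\Psi_j\mathcal B\qquad\forall j\in\Z.
\]
Let $h$ be as in Definition \ref{def:abs}(b) and $S:=\sup h<\infty$. Taking $P'=X=O_j$ in \eqref{sub} shows that $h(O_j)=0$. The function $h\circ\Psi_j$ is convex in each variable on $\mathcal K$, with values in $[0,S]$. Its slopes on $\mathcal B$ are thus at most $20S/(19c)$, and its oscillation on $\mathcal B$ is at most $6S/19$. So the set $\{h\leq S/2\}$ contains every $\Psi_j\mathcal B$. This set is stable by \eqref{sub}, hence equal to $\cV$. Therefore $S=0$ and $\cV$ is absorbing.

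\medskip
\noindent{\bf 5)} {\it Conclusion.}

\smallskip\noindent
Let $s_j$ be the first coordinate of $O_j$, and let $v$ and $z_0$ be as in the theorem. The field $Y_v:=(v,f_1(v),f_2(v))$ solves \eqref{lin}, and $Y_v(z_0)=O_j\in\cV$. So $Y_v\in C(\bar\Omega,\cV\cap\Gamma)$ if $\Omega$ is small. Take $\phi\in C_c^\infty(\Omega)$ with $\partial^2_{x_1x_1}\phi(z_0)=0\neq\partial_t\phi(z_0)$, so small that
\[
Y_0:=Y_v+(\partial^2_{x_1x_1}\phi,\partial_t\phi,0)\in C(\bar\Omega,\cV).
\]
This field solves \eqref{lin}, and it lies off $\bar\Gamma$ near $z_0$. For each $W$ from Proposition \ref{prop:ci}, we have $Y_0+W=(u,f_1(u),f_2(u))$ for a very weak solution $u$ with the stated properties. The fields $W$ are nonzero and tend to $0$ in $\mathcal D'$, so infinitely many of these solutions are distinct.\qed

\subsection{Power nonlinearities: Proof of Theorem \ref{thm:pme}}\label{sec:pme}

Let $a:=1/m_1$ and $b:=m_2/m_1$, so that $a<1$ and $b>a+1$. The curve $\Gamma$ is the orbit of $E:=(1,1,1)$ under the dilations $D_k:=\diag(k^a,k,k^b)$, $k>0$. We label the orbits by $\pi(s,p,q):=(s/p^a,q/p^b)$.

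\medskip
\noindent{\bf 1)} {\it A triangle.}

\smallskip\noindent
We use three large parameters $\sigma$, $k$ and $H$. The point $P_1:=(2^{-a},1,H)$ lies strictly between $X^1:=D_{1/2}E$ and
\[
P_1':=\big(2^{-a},\ \sigma,\ (2\sigma-1)H-(2\sigma-2)2^{-b}\big),
\]
on a line where $s$ is constant. Let $P_2=(\ell,1,k^b)$ be the point with $p=1$ on the segment between $X^2:=D_kE$ and
\[
P_2':=\big((2k)^{-a},\ 1/k,\ k^b\big).
\]
On that segment $q$ is constant, and $0<\ell\leq(2k)^{-a}+k^a/(k+1)$ tends to $0$ as $k\to\infty$. Let $\Delta$ be the open triangle with vertices $\pi(E)=(1,1)$, $\pi(P_1)=(2^{-a},H)$ and $\pi(P_2)=(\ell,k^b)$. We choose the parameters so that
\begin{equation}\label{land}
\pi(P_1')\in\Delta\qquad\text{and}\qquad\pi(P_2')\in\Delta.
\end{equation}

Since $b>a+1$, we can fix $\sigma>1$ with $(2\sigma-1)\sigma^{-b}<\sigma^{-a}$. The point $y:=((2\sigma)^{-a},(2\sigma-1)\sigma^{-b})$ is then interior to the triangle with vertices $(1,0)$, $(2^{-a},1)$ and $(0,0)$. Fix $k$ so large that $\ell<2^{-a}$ and that this remains true with $(\ell,0)$ instead of $(0,0)$. After dividing second coordinates by $H$, $\Delta$ tends to the latter triangle and $\pi(P_1')$ tends to $y$ as $H\to\infty$. So $\pi(P_1')\in\Delta$ for large $H$. If also $H>k^{2b}$, then $\pi(P_2')=(2^{-a},k^{2b})$ lies directly below $\pi(P_1)$ and above the opposite side. This proves \eqref{land}.

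\medskip
\noindent{\bf 2)} {\it An absorbing set.}

\smallskip\noindent
Let $U:=\pi^{-1}(\Delta)\subset(0,\infty)^3$ and $\cV:=\cV(U)$. Write $P_i=\lambda_iP_i'+(1-\lambda_i)X^i$ with $0<\lambda_i<1$. By \eqref{land}, $D_rP_i\in\cV$ for all $r>0$. There is $\theta<1$ such that $\lambda_iP_i'\leq\theta P_i$ componentwise for $i=1,2$. Let $h$ be as in Definition \ref{def:abs}(b) and $S:=\sup_\cV h/|\cdot|$. By \eqref{sub},
\[
h(D_rP_i)\leq\lambda_ih(D_rP_i')\leq\theta S|D_rP_i|.
\]
Each point of $U$ lies in a triangle with vertices $D_rP_1$, $D_rP_2$ and $D_rE\in\Gamma$, on which $p$ is constant. Two more uses of \eqref{sub} give $h\leq\theta S|\cdot|$ on $U$. The set where this inequality holds is stable, hence equal to $\cV$. Therefore $S=0$ and $\cV$ is absorbing.

\medskip
\noindent{\bf 3)} {\it Conclusion.}

\smallskip\noindent
Pick $(1,c_1,c_2)\in U$. By dilation, $(s,c_1s^{m_1},c_2s^{m_2})\in U$ for all $s>0$. Let $v\geq0$ be the entropy solution of
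\[
\partial_tv=c_1\partial^2_{x_1x_1}v^{m_1}+c_2\Delta'v^{m_2},\qquad v(\cdot,0)=u_0.
\]
It is continuous for $t>0$ by Theorem \ref{thm:cont}. The field $Y_0:=(v,c_1v^{m_1},c_2v^{m_2})$ solves \eqref{lin} and is integrable on bounded time intervals. It takes its values in $U$ on the nonempty open set $\mathcal O:=\{t>0,\ v>0\}$, and it equals $0\in\bar\Gamma$ elsewhere.

Given $0<\veps\leq1$, cover almost all of $\mathcal O$ by disjoint balls $\Omega_n$ with $\bar\Omega_n\subset\mathcal O$ and radius at most $\veps$. In each of them take some $W_n$ from Proposition \ref{prop:ci}. Since $W_n$ has zero mean and $Y_0+W_n$ has nonnegative components, $\|W_n\|_{L^1}\leq2\iint_{\Omega_n}|Y_0|$. So $W:=\sum_nW_n$ converges in $L^1(\R^d\times(-\infty,T))$ for all $T$, solves \eqref{lin} in $\R^{d+1}$, and vanishes for $t<0$. In particular, its first component has zero integral in $x$ for a.e. $t$.

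We have $Y_0+W=(u,u^{m_1},u^{m_2})$ a.e., where $u$ is a very weak solution with the stated properties. Finally, $W\neq0$ because $U\cap\bar\Gamma=\emptyset$, and $W\to0$ in $\mathcal D'$ as $\veps\to0^+$. We thus obtain infinitely many solutions.\qed

\appendix

\section{Complementary proof for the relaxation}\label{app}

The argument is standard in the calculus of variations. We give it because \eqref{lin} has different orders in $x$ and $t$.

\begin{proof}[Proof of Lemma \ref{lem:relax}]
Say that $W\in\sW$ is admissible at $P$ if $P+W$ takes its values in $\cV$. The choice $W=0$ gives $\psi^\flat\leq\psi$. If $W$ is admissible at $P$, it is admissible at nearby points, so $\psi^\flat$ is upper semicontinuous by Fatou's lemma.

\medskip
\noindent{\bf 1)} {\it If $W$ is admissible at $P$, then}
\begin{equation}\label{jensen}
\psi^\flat(P)\leq\int_\sC\psi^\flat(P+W).
\end{equation}
Let $Y:=P+W$ and $\veps>0$. At each Lebesgue point $z\in\sC$ of $\psi^\flat(Y)$, choose $W_z$ admissible at $Y(z)$ with $\int_\sC\psi(Y(z)+W_z)<\psi^\flat(Y(z))+\veps$. On every small enough box $\mathsf B$ centered at $z$, the copy $W_{\mathsf B}$ of $W_z$ satisfies $Y+W_{\mathsf B}\in\cV$ and, by Fatou's lemma,
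\[
\fint_{\mathsf B}\psi(Y+W_{\mathsf B})\leq\fint_{\mathsf B}\psi^\flat(Y)+2\veps.
\]
By Vitali's theorem, finitely many disjoint such boxes cover $\sC$ up to a set of measure $\veps$. The field $W+\sum W_{\mathsf B}$ is admissible at $P$, and $\psi(Y)$ is bounded. Letting $\veps\to0^+$ gives \eqref{jensen}.

\medskip
\noindent{\bf 2)} {\it Convexity.} Let $P=\lambda P'+(1-\lambda)P''$ with $0<\lambda<1$, $[P',P'']\subset\cV$ and $P'-P''=(s_0,p_0,q_0)\in\Lambda$. Take a smooth $1$-periodic $\vartheta$ with $-\lambda\leq\vartheta''\leq1-\lambda$, such that $\vartheta''$ equals $1-\lambda$ and $-\lambda$ on proportions at least $\lambda-\veps$ and $1-\lambda-\veps$ of a period. Take also $\chi\in C_c^\infty(\sC,[0,1])$ equal to $1$ outside a set of measure $\veps$. For all $\phi_1,\phi_2,\phi_3\in C_c^\infty(\sC)$, the field
\[
W=\big(\partial^2_{x_1x_1}\phi_1+\Delta'\phi_2,\ \ \partial_t\phi_1+\Delta'\phi_3,\ \ \partial_t\phi_2-\partial^2_{x_1x_1}\phi_3\big)
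\]
belongs to $\sW$. If $s_0=0$, we set $y:=t$ and
\[
(\phi_1,\phi_2,\phi_3):=n^{-1}\chi\,\vartheta'(ny)\,(p_0,q_0,0).
\]
If $p_0q_0\leq0$, we write $(p_0,q_0)=c\,(\xi_2^2,-\xi_1^2)$ with $c\in\R$ and $\xi_1^2+\xi_2^2=1$, and we set $y:=\xi_1x_1+\xi_2x_2$ and
\[
(\phi_1,\phi_2,\phi_3):=n^{-2}\chi\,\vartheta(ny)\,(s_0,s_0,c).
\]
In both cases $W=\chi\,\vartheta''(ny)(P'-P'')+O(1/n)$ uniformly, so $W$ is admissible at $P$ for large $n$. Insert it in \eqref{jensen}, and let $n\to\infty$ and then $\veps\to0^+$. Since $\psi^\flat$ is upper semicontinuous and bounded near $[P',P'']$, we obtain $\psi^\flat(P)\leq\lambda\psi^\flat(P')+(1-\lambda)\psi^\flat(P'')$.
\end{proof}

\end{document}
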